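\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\F}{\mathbb F_2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\df}{def}

\title{Random hierarchies and the Euler characteristic of cubulated manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hopf--Thurston conjecture for cubulated groups: if the fundamental group of a closed aspherical $2k$-manifold $M$ acts properly and cocompactly on a CAT(0) cube complex, then $(-1)^k\chi(M)\geq0$. The cube complex need not be a manifold, and the group need not be virtually special or residually finite. In every dimension we construct a rank function on the mod $2$ group algebra whose Betti numbers vanish outside the middle degree. The proof replaces finite covers with measured laminations, obtained by colouring the walls at random.
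\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The sign of the Euler characteristic}
The Hopf--Thurston conjecture predicts that a closed aspherical manifold $M$ of dimension $2k$ satisfies
\begin{equation}\label{hopf}
(-1)^k\chi(M)\geq 0 .
\end{equation}
The usual route to this inequality is Singer's conjecture, according to which the $L^2$-Betti numbers of $M$ vanish outside the middle degree \cite[Ch.~11]{Lu}.

Call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. We prove \eqref{hopf} whenever $\pi_1M$ is cubulated. This is a condition on the group alone. The cube complex may have much larger dimension than $M$, and its links need not be spheres, so there is no local formula for $\chi(M)$ whose terms are known to have a sign.

\subsection*{A random hierarchy}
One would like to cut the complex along one family of disjoint walls after another. But the walls of a compact cube complex may cross themselves, and there may be no finite cover in which to separate them: cubulated groups can be simple \cite{BM}. Even the walls of a CAT(0) cube complex of bounded degree cannot always be coloured with finitely many colours so that crossing walls differ \cite{CH}.

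We therefore pass to a measured lamination, in three steps.
\begin{enumerate}
\item We colour the walls at random with $N$ colours, delete the cubes in which two walls have the same colour, and take the universal cover. Only a fraction $O(1/N)$ of the cubes is lost.
\item Random labels on the new walls give a cocycle with finite kernel to a product of $N$ free groups.
\item Adjoining these free groups one at a time, we construct a von Neumann regular ring $\cU$ of characteristic two, over which every leafwise homology module has a dimension.
\end{enumerate}
A Steenrod square argument shows that the homology above the middle degree has dimension $O(1/N)$. We then let $N$ tend to infinity.

\subsection*{Related works}
We list the earlier results closest to ours, according to their hypothesis.

\subsubsection*{A cubical manifold}
For manifolds that are themselves nonpositively curved cube complexes, Charney and Davis \cite{CD} reduced \eqref{hopf} to an inequality for flag spheres. Davis and Okun \cite{DO} proved it for flag $3$-spheres, and Choi \cite{Ch} has recently proved it in all dimensions.

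\subsubsection*{A virtually special group}
Choi \cite{Ch} proves Singer vanishing for finite aspherical Poincar\'e complexes over $\F$ whose fundamental group virtually embeds in a right-angled Artin group. This covers the virtually special groups of \cite{HW}, and it is the closest earlier result. The strategy of proving vanishing over $\F$ comes from there, although we use none of its statements. Our squaring argument is also related to van Kampen's obstruction \cite{BKK,ADOS} and to anisotropy in characteristic two \cite{PP}. We claim no originality for that principle, only for the approximate form needed here.

\subsubsection*{Other manifolds}
Singer's conjecture is known for K\"ahler hyperbolic manifolds \cite{Gr}, and a proof in dimension four is given in \cite{OAI}. Okun and Schreve \cite{OS} study it by cutting along hierarchies of hypersurfaces. Its mod $p$ version for hyperbolic manifolds is the subject of \cite{Hy}.

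\subsubsection*{Relations and rank functions}
Betti numbers of measured equivalence relations are due to Gaboriau \cite{Ga}. Our algebra follows Schofield \cite{Sch}, including the device of adjoining generic maps. See \cite{FGS} for recent combination theorems on embeddings of group algebras in division rings.

\subsection*{Summary of our results}
In Sect.~\ref{construction} we construct the lamination and the ring $\cU$. The algebraic core is Prop.~\ref{step}, on crossed products of a regular rank ring by a free group.

Our main result is Th.~\ref{main}. Let $Y$ be a compact nonpositively curved cube complex that is a Poincar\'e complex of dimension $n$ over $\F$. Then $\F[\pi_1Y]$ has a Sylvester rank function for which the Betti numbers of $Y$ vanish in every degree other than $n/2$. Inequality \eqref{hopf} follows for all closed aspherical manifolds with cubulated fundamental group.

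In Sect.~\ref{examples} we show that Davis's reflection trick preserves this class. This gives manifolds to which the theorem applies, whose groups are not residually finite and whose construction provides no nonpositively curved cubical structure on the manifold.

We do not compare our rank function with the von Neumann rank. Thus we obtain the sign of $\chi$, but not the vanishing of the $L^2$-Betti numbers themselves.

\section{Construction}\label{construction}

\subsection{Rank rings}

\subsubsection{Rank functions}
An \emph{$I$-ring} is an $\F$-linear category with object set $I$. A ring is the case of one object. Homomorphisms are the identity on objects, while automorphisms may permute them. A \emph{matrix} is a morphism between finite direct sums of objects. Modules are right modules unless stated otherwise, and $P,Q$ always denote finitely generated projective modules.

A \emph{(Sylvester) rank function} assigns a real number $\rho(A)\geq0$ to each matrix, with $\rho(0)=0$, $\rho(1_o)=1$ for $o\in I$, and
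\[
\rho(AB)\leq\min(\rho(A),\rho(B)),\qquad
\rho\begin{pmatrix}A&C\\0&B\end{pmatrix}\geq\rho\begin{pmatrix}A&0\\0&B\end{pmatrix}=\rho(A)+\rho(B).
\]
It is subadditive. It extends to maps $\alpha\colon Q\to P$, and we put $\dim P=\rho(1_P)$. The map $\alpha$ is \emph{full} if $\rho(\alpha)=\dim P=\dim Q$.

A \emph{rank ring} is a von Neumann regular $I$-ring with a rank function that is positive on nonzero matrices. Over a rank ring all modules are flat, finitely generated submodules of projective modules are direct summands, and $\rho(\alpha)=\dim\im\alpha$; see \cite{Go}. In particular, for each matrix $A$ there are idempotent matrices $e,f$ with
\begin{equation}\label{kill}
eA=0=Af,\qquad \rho(1-e)=\rho(1-f)=\rho(A).
\end{equation}

\subsubsection{Universal localization}
Let $\cS_\Sigma$ be the universal localization of $\cS$ at a set $\Sigma$ of maps between finitely generated projectives. Two maps $\alpha,\beta$ are \emph{stably associated} if $\alpha\oplus1_P=u(\beta\oplus1_Q)v$ with $u,v$ invertible. We use the following facts from \cite[Ch.~4 and 7]{Sch}. They are stated there for rings, and pass to $I$-rings by taking the union over the finite subsets of $I$.
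\begin{enumerate}
\item[(L1)] Every $\cS_\Sigma$-map between projectives induced from $\cS$ is stably associated with a map induced from $\cS$, with $P,Q$ induced from $\cS$ (Cramer's rule).
\item[(L2)] $\cS_\Sigma\otimes_\cS\cS_\Sigma=\cS_\Sigma$ and $\Tor_1^\cS(\cS_\Sigma,\cS_\Sigma)=0$.
\item[(L3)] A rank function for which the maps in $\Sigma$ are full extends to $\cS_\Sigma$. The extension is unique, by (L1).
\item[(L4)] Let $d\geq0$ be a function on finitely presented modules that is additive on direct sums and equals $1$ on each $1_o\cS$. Suppose that $d(M_3)\leq d(M_2)\leq d(M_1)+d(M_3)$ whenever $M_1\to M_2\to M_3\to0$ is exact. Then $\rho(\alpha)=d(P)-d(\coker\alpha)$ is a rank function.
\end{enumerate}

\subsubsection{Envelopes}\label{envelopes}
A bimodule $M$ over a rank ring $\cA$ is \emph{negligible} if, for all $m\in1_oM1_{o'}$ and $\varepsilon>0$, there are $a\in\End(o)$ and $b\in\End(o')$ with
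\[
amb=0,\qquad\rho(1-a)<\varepsilon,\qquad\rho(1-b)<\varepsilon .
\]
Given $a_1,a_2$, formula \eqref{kill} provides $e$ with $e=ea_1=ea_2$ and $\rho(1-e)\leq\rho(1-a_1)+\rho(1-a_2)$, and similarly on the right. So finitely many elements can be killed by the same $a,b$. Negligible bimodules are closed under direct sums, subobjects, quotients and extensions.

If $\cA\to\cA'$ is a rank-preserving map of rank rings and $M$ is negligible, so is $\cA'\otimes_\cA M\otimes_\cA\cA'$. Indeed, to kill $a'\otimes m\otimes b'$, use \eqref{kill} to choose $e,f$ with $ea'(1-a)=0$ and $(1-b)b'f=0$.

A homomorphism $\cB\to\cA$ to a rank ring is an \emph{envelope} if the cone of the multiplication $\cA\Lt_\cB\cA\to\cA$ has negligible homology.

\subsection{Construction of the lamination}\label{lamination}
Let $G$ be a torsion-free group acting properly and cocompactly on a CAT(0) cube complex $X$, and put $Y=X/G$. After one cubical subdivision, the edges have a $G$-invariant orientation in which opposite sides of a square are parallel. Let $\Delta$ bound the degrees of the vertices. For standard facts on walls and convexity we refer to \cite{Sa,BH}.

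Fix $N\geq2$. The constants in $O(1/N)$ below do not depend on $N$.

\subsubsection{Colours}
Give the walls of $X$ independent uniform colours in $\{1,\dots,N\}$, and call the colouring $\kappa$. A cube is \emph{good} if the walls that cross it have distinct colours. The good cubes form a subcomplex $X_\kappa$ containing the $1$-skeleton.

A link of $X_\kappa$ is the clique complex of a subgraph of the corresponding link of $X$, so it is flag. Hence the universal cover $\widetilde X_\kappa$ is a CAT(0) cube complex. Its walls inherit colours, and crossing walls have different colours.

\subsubsection{Labels}
Put $\ell=16\Delta^2$. Let $F_i$ be the free group on $a_{i,1},\dots,a_{i,\ell}$, and let
\[
\Gamma=F_1\times\dots\times F_N .
\]
Given $\kappa$, give the walls of $\widetilde X_\kappa$ independent uniform labels in $\{1,\dots,\ell\}$. Send an oriented edge to $a_{i,m}$ if its wall has colour $i$ and label $m$. The boundary of a square goes to a commutator of elements from different factors. So the product $c(u,v)\in\Gamma$ along an edge path from $u$ to $v$ depends only on $u$ and $v$.

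\begin{lem}\label{finite}
Almost surely, $\{v\mid c(u,v)=g\}$ is finite for every vertex $u$ and every $g\in\Gamma$.
\end{lem}

\begin{proof}
Condition on $\kappa$. A combinatorial geodesic of length $d$ from $u$ to $v$ crosses $d$ distinct walls, whose labels are independent. If $c(u,v)=1$, then the letters of each colour admit a non-crossing pairing in which paired letters have equal labels. There are at most $2^d$ systems of such pairings, and each one matches the labels with probability $\ell^{-d/2}$. Thus the expected number of $v$ with $c(u,v)=1$ is at most
\[
\sum_{d\geq0}\Delta^d2^d\ell^{-d/2}=\sum_{d\geq0}2^{-d}<\infty .
\]
This proves the case $g=1$, simultaneously for the countably many $u$. If $c(u,v_0)=g$, then $c(u,v)=g$ is equivalent to $c(v_0,v)=1$.
\end{proof}

\subsubsection{The relation and its algebra}
Give also the vertices of $\widetilde X_\kappa$ independent uniform tags in $[0,1]$. Let $\mathbb T$ be the universal cover of the graph $Y^{(1)}$, with deck group $\pi$. The tree $\mathbb T$ covers the $1$-skeleton of every $\widetilde X_\kappa$. So colours, labels and tags pull back to a random function on the edges and vertices of $\mathbb T$. Its law is a $\pi$-invariant Borel probability measure on the space $\Omega$ of such functions.

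Put $B=(\Omega\times\mathbb T^{(0)})/\pi\cong\Omega\times Y^{(0)}$, with the product probability measure $\mu$, which has no atoms. Declaring $(\omega,u)$ equivalent to $(\omega,v)$ defines a measure-preserving equivalence relation $\cR$ on $B$. Almost surely the tags are distinct, so the stabilizer of $\omega$ is the deck group of $\mathbb T\to\widetilde X_\kappa^{(1)}$. Hence each class of $\cR$ is the vertex set of a complex $\widetilde X_\kappa$, which we call a \emph{leaf}, and $c$ is a cocycle $\cR\to\Gamma$. Null sets will be ignored.

Let $\Lambda$ be the convolution algebra of the Borel functions $\cR\to\F$ that vanish beyond some distance from the diagonal. It is spanned by the Borel partial bijections of bounded displacement. It contains the Boolean ring $R$ of Borel functions $B\to\F$, and transposition is an involution $*$ on it. The cocycle gives a grading $\Lambda=\bigoplus_{g\in\Gamma}\Lambda_g$, with $\Lambda_g^*=\Lambda_{g^{-1}}$.

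\subsection{Adjoining a free group}
Let $F$ be free on a finite set $S$, and let it act on an $I$-ring $\cB$. The crossed product $\cB\rtimes F$ is obtained by adjoining isomorphisms $t_s\colon o\to so$, for $s\in S$ and $o\in I$, with $t_sb=s(b)t_s$. We write $\cB\langle\Xi\rangle$ for the result of freely adjoining a set $\Xi$ of arrows.

Put $\cB'=(\cB\rtimes F)\langle\Xi\rangle$ and $E_\cB=\bigoplus_s\cB t_s\oplus\bigoplus_\xi\cB\xi\cB$. Both are projective as left and as right $\cB$-modules. The standard exact sequence \cite{BD}
\[
0\to\cB'\otimes_\cB E_\cB\otimes_\cB\cB'\to\cB'\otimes_\cB\cB'\to\cB'\to0
\]
gives, for a right $\cB'$-module $V'$ and a left $\cB'$-module $V$,
\begin{equation}\label{cone}
V'\Lt_{\cB'}V\simeq\operatorname{cone}\Big(\bigoplus_{s}V'\Lt_\cB V\ \oplus\bigoplus_{\xi\colon o\to o'}V'1_{o'}\otimes_{\F}1_oV\longrightarrow V'\Lt_\cB V\Big).
\end{equation}

\begin{prop}\label{step}
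Let $\cA$ be a rank ring over which every nonnegative real number is the dimension of a finitely generated projective module. Let $F$ act on $\cA$ preserving the rank, and let $\Xi$ contain infinitely many arrows between each ordered pair of objects. Put $\cS=(\cA\rtimes F)\langle\Xi\rangle$. There is an envelope $\cS\to\cA'$, rank-preserving on $\cA$, with the following properties.
\begin{enumerate}
\item[(i)] Every automorphism or anti-automorphism of $\cS$ that preserves $\cA$ and its rank induces a unique one of $\cA'$, and this preserves the rank.
\item[(ii)] If $\cB\to\cA$ is an $F$-equivariant envelope, then $(\cB\rtimes F)\langle\Xi\rangle\to\cA'$ is an envelope.
\end{enumerate}
\end{prop}

\begin{proof}
Put $E=\cA\oplus E_\cA\subset\cS$. For $\cA$-modules $P,Q$, an $\cA$-map $\alpha\colon Q\to P\otimes_\cA E$ induces an $\cS$-map between the induced modules. We call such maps \emph{linear} and write $\alpha\colon Q\to P$.

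For a finitely generated submodule $P'\subset P$, put $P''=P/P'$, and let $\alpha''$ be the composite $Q\to P''\otimes E$. Its image is projective. Define
\[
\df(\alpha)=\sup_{P'}\big(\dim P''-\dim\im\alpha''\big)\geq0 .
\]

\smallskip\noindent
\emph{Step 1: a rank function on $\cS$.}
Let $\cT$ be the triangular category formed by two copies of $\cA$, on $I\times\{-\}$ and $I\times\{+\}$, with $E$ as the morphisms from the first copy to the second. Its modules are pairs $(M_+,M_-)$ with a map $M_+\otimes E\to M_-$. The modules $P^+=(P,P\otimes E)$ and $Q^-=(0,Q)$ are projective.

Consider a finitely generated submodule of $P^+\oplus Q^-$. Its first component is a summand $P'$ of $P$. Its second component is $(P'\otimes E)\oplus Q'$, where $Q'$ is a finitely generated submodule of the projective module $(P''\otimes E)\oplus Q$. So the submodule is isomorphic to $P'^+\oplus Q'^-$.

Thus $\cT$ is right semihereditary, and all its finitely generated projectives have this form. Put $\dim(P^+\oplus Q^-)=\dim P+\dim Q$. Projective resolutions give an additive Euler characteristic $\chi$ on the abelian category of finitely presented $\cT$-modules. Let
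\[
d(M)=\sup\{\chi(M'')\mid M''\text{ is a finitely presented quotient of }M\}.
\]
Then $d=\dim$ on projectives. If $M_1\to M_2\to M_3\to0$ is exact, every quotient of $M_2$ is an extension of a quotient of $M_3$ by a quotient of $M_1$. The hypotheses of (L4) follow, and we obtain a rank function $\rho$ on $\cT$. The description of submodules shows that, for $\alpha\colon Q^-\to P^+$,
\begin{equation}\label{rank}
\rho(\alpha)=\dim P-\df(\alpha).
\end{equation}

Since $F$ preserves dimensions, the arrows $1,t_s\in E$ are full. Inverting them turns $\cT$ into a category equivalent to $\cS$, and turns all maps between projective $\cT$-modules into linear maps. By (L3) we obtain a rank function $\rho$ on $\cS$. It satisfies \eqref{rank}, and therefore extends the rank of $\cA$. By (L1), every $\cS$-map between projectives induced from $\cA$ is stably associated with a linear map.

A linear map $\alpha$ factors through $P'\oplus\im\alpha''$ for every $P'$. This has two consequences.
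\begin{enumerate}
\item[(a)] For every $\varepsilon>0$, the map $\alpha$ factors through a projective of dimension at most $\rho(\alpha)+\varepsilon$.
\item[(b)] $\rho$ is the largest rank function on $\cS$ that extends the rank of $\cA$.
\end{enumerate}

Let $\cV$ be the localization of $\cS$ at all full maps between projectives induced from $\cA$. Inverting the linear ones gives the same result, so $\cV$ is equivalent to a localization of $\cT$. Hence $\rho$ extends to $\cV$, and every matrix over $\cV$ is stably associated with a linear map. Put
\[
\fn=\{a\in\cV\mid\rho(a)=0\},\qquad\cA'=\cV/\fn .
\]
Statement (i) follows from (b).

\smallskip\noindent
\emph{Step 2: $\cA'$ is regular.}
It suffices to find a generalized inverse modulo $\fn$ for a linear map $\alpha\colon Q\to P$. Choose $Q_1$ with $\dim Q_1=\df(\alpha)$. Realize $P$ and $Q_1$ as summands of free modules. Let $x\colon Q_1\to P$ be the compression of a matrix $(\xi_{ij})$ of distinct arrows of $\Xi$ that do not occur in $\alpha$.

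Suppose $P''\neq0$, and let $p_i\in P''$ be the images of the free generators. The map $x''$ sends $(q_j)$ to $\sum p_i\otimes\xi_{ij}q_j$. The summand of $P''\otimes E$ indexed by $\xi_{ij}$ is a tensor product over $\F$, and some $p_i$ is nonzero. So $x''$ is injective, and its image meets $\im\alpha''$ trivially. It follows that $\beta=(\alpha\ \ x)\colon Q\oplus Q_1\to P$ has $\df(\beta)=0$, that is, $\rho(\beta)=\dim P$.

The opposite category of $\cS$ is of the same form as $\cS$, and by (b) it carries the same rank function. So we may apply the same argument to the dual of $\beta$. It gives $y\colon Q\oplus Q_1\to P_1$, with $\dim P_1=\dim Q+\dim Q_1-\dim P$, such that $\binom{\beta}{y}$ is full. This map is invertible over $\cV$. Hence $\alpha b+xb'=1_P$ for some $b,b'$ over $\cV$.

Put $u=\alpha-\alpha b\alpha=xb'\alpha$. Row and column operations give
\[
\rho(\alpha)+\rho(x)=\rho\begin{pmatrix}\alpha&x\\ \alpha&0\end{pmatrix}
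=\rho\begin{pmatrix}\alpha&x&0\\ \alpha&0&u\end{pmatrix}\geq\rho(\beta)+\rho(u).
\]
The left side is at most $\rho(\alpha)+\dim Q_1=\dim P=\rho(\beta)$. So $\rho(u)=0$, and $\cA'$ is a rank ring.

\smallskip\noindent
\emph{Step 3: $\cS\to\cA'$ is an envelope.}
Since $\cA$ is regular, \eqref{cone} shows that $\Tor^\cS_m=0$ for $m\geq2$. With (L2), this gives $\cV\Lt_\cS\cV\simeq\cV$, and so $\cA'\Lt_\cS\cA'\simeq\cA'\Lt_\cV\cA'$. The homology is $\cA'$ in degree $0$, is $\fn/\fn^2$ in degree $1$, and vanishes in higher degrees. We must show that $\fn/\fn^2$ is negligible.

Let $a\in\fn$ and $\varepsilon>0$. By (a), some $a\oplus1_{P_0}$ factors through a projective $P_2$ with $\dim P_2\leq\dim P_0+\varepsilon$. Write the factorization as
\[
\begin{pmatrix}a&0\\0&1\end{pmatrix}=\begin{pmatrix}b_1\\b_2\end{pmatrix}\begin{pmatrix}c_1&c_2\end{pmatrix}.
\]
Then $p=1-c_2b_2$ is an idempotent of rank at most $\varepsilon$, and $a=(b_1p)(pc_1)$. By \eqref{kill} in $\cA'$, there are $e,f$ with $\rho(1-e),\rho(1-f)\leq\varepsilon$ such that $eb_1p$ and $pc_1f$ have entries in $\fn$. Thus $eaf\in\fn^2$.

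\smallskip\noindent
\emph{Step 4: proof of \textup{(ii)}.}
Compare \eqref{cone} for $\cB$ and for $\cA$, with $V=V'=\cA'$. The terms indexed by $\Xi$ agree. On each of the other terms, the comparison map is obtained from $\cA\Lt_\cB\cA\to\cA$ by applying the exact functor $\cA'\otimes_\cA-\otimes_\cA\cA'$. Its cone has negligible homology by \ref{envelopes}. Step~3 now gives (ii).
\end{proof}

\subsection{The coefficient ring $\cU$}

\begin{prop}\label{ring}
There are a rank ring $\cU$ with one object, a rank-preserving involution on it, and an involution-preserving homomorphism $\Lambda\to\cU$, such that $\rho(1_A)=\mu(A)$ for Borel sets $A\subset B$, and $\Tor_m^\Lambda(\cU,\cU)$ is negligible for all $m>0$.
\end{prop}

\begin{proof}
Put $\Gamma_i=F_1\times\dots\times F_i$ and $\Gamma^i=F_{i+1}\times\dots\times F_N$. As in Cohen--Montgomery duality \cite{CM}, let $\cC_i$ be the category with object set $\Gamma$ and
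\[
\operatorname{Hom}_{\cC_i}(\gamma',\gamma)=\bigoplus_{g\in\gamma^{-1}\Gamma_i\gamma'}\Lambda_g .
\]
The group $\Gamma$ acts by left translation of the objects, commuting with the involution. We have $\cC_i=\cC_{i-1}\rtimes F_i$, where $t_s\colon\gamma\to s\gamma$ is the element $1\in\Lambda$. In $\cC_N$ all objects are isomorphic and have endomorphism ring $\Lambda$.

\smallskip\noindent
\emph{An envelope of $\cC_0$.}
Let $\operatorname{Hom}_{\cA_0}(\gamma',\gamma)$ consist of all Borel functions $\{c=\gamma^{-1}\gamma'\}\to\F$. For a finite set $J\subset\Gamma$, declare $(u,\gamma)$ and $(v,\gamma')$ in $B\times J$ equivalent if $(u,v)\in\cR$ and $c(u,v)=\gamma^{-1}\gamma'$. This relation preserves the measure, and by Lemma~\ref{finite} its classes $[z]$ are finite.

A matrix $A$ over $\cA_0$ with objects in $J$ is thus a Borel family of finite matrices $A_{[z]}$. So $\cA_0$ is regular. It is a rank ring for
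\[
\rho(A)=\int_{B\times J}\frac{\operatorname{rank}A_{[z]}}{\#[z]}\,dz .
\]
This does not depend on $J$, because $\cR$ preserves $\mu$. It is invariant under $\Gamma$ and under $*$, and it gives each idempotent of $R$ its measure. As $\mu$ has no atoms, every nonnegative real number is a dimension.

Let $\cC_0(J)\subset\cA_0(J)$ be the rings formed by the morphisms between objects of $J$. Let $Z_m$ be the indicator of the union of the classes of diameter at most $m$ in their leaf. It is a central idempotent of both rings, $Z_m\cC_0(J)=Z_m\cA_0(J)$, and $\rho(1-Z_m)\to0$. Hence $Z_m$ kills the homology of the cone of $\cA_0(J)\Lt_{\cC_0(J)}\cA_0(J)\to\cA_0(J)$. Every homology class of the corresponding cone for $\cC_0\to\cA_0$ comes from some finite $J$. So $\cC_0\to\cA_0$ is an envelope.

\smallskip\noindent
\emph{Induction.}
Put $\cB_0=\cC_0$. Suppose that $\cB_{i-1}\to\cA_{i-1}$ is an envelope, equivariant for $\Gamma^{i-1}$ and $*$, and that these preserve the rank.

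Let $\Xi_i$ consist of arrows $\xi_{\gamma,\gamma',m}\colon\gamma'\to\gamma$ and $\xi^*_{\gamma,\gamma',m}\colon\gamma\to\gamma'$, for $\gamma,\gamma'\in\Gamma$ and $m\in\mathbb N$. The group $\Gamma^i$ permutes them freely, by translating $\gamma$ and $\gamma'$. Put
\[
\cB_i=(\cB_{i-1}\rtimes F_i)\langle\Xi_i\rangle,\qquad t_s^*=t_s^{-1}.
\]
Since $\Gamma^i$ commutes with $F_i$, Prop.~\ref{step} gives an envelope $\cB_i\to\cA_i$ that is equivariant for $\Gamma^i$ and $*$.

If $F_i$ permutes a set of free arrows freely, then in the crossed product one may keep just one arrow from each orbit. By induction, $\cB_i$ is therefore obtained from $\cC_i$ by adjoining free arrows that $\Gamma^i$ permutes freely. In particular $\cB_N=\cC_N\langle\Xi'\rangle$ for some $\Xi'$. By \eqref{cone} with trivial $F$, the map
\[
\Tor_m^{\cC_N}(\cA_N,\cA_N)\longrightarrow\Tor_m^{\cB_N}(\cA_N,\cA_N)
\]
is injective for $m>0$. So its source is negligible. Take $\cU=\End_{\cA_N}(1)$.
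\end{proof}

\section{Homological results}\label{results}

We keep the notation of Sect.~\ref{lamination}. We triangulate $X$ and the leaves by barycentric subdivision, and order the vertices of each simplex by the dimensions of the corresponding cubes.

\subsection{Chains on the leaves}\label{chains}
Let $B_j$ be the Borel space of $j$-simplices in the leaves. Assign to each simplex the initial corner of its smallest cube. This \emph{base vertex} map $B_j\to B$ has fibres of bounded size, so $\mu$ lifts to a measure on $B_j$. Let $R_j$ be the ring of Borel functions $B_j\to\F$. For a left $\Lambda$-module $V$, put
\[
C_j(V)=R_j\otimes_RV .
\]
Its elements serve both as chains and as cochains.

A \emph{local operator} is a Borel $\F$-valued function on pairs of simplices in a common leaf, vanishing beyond some distance. Through the base vertices it is a matrix over $\Lambda$, so it acts on the groups $C_j(V)$. An identity between local operators can be checked on finite chains in each leaf. Examples are the boundary $\partial$, the coboundary $\delta$, and the restriction to a Borel set of simplices.

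The complex $C_*(\cU)$ consists of finitely generated projective right $\cU$-modules. The chains supported on a Borel set form a summand whose dimension is the measure of that set. We put
\[
b_j^N=\dim H_j(C_*(\cU)).
\]

\subsubsection{Squares}
Partial bijections act diagonally on $W=V\otimes_RV$, making it a $\Lambda$-module, and $C_j(W)=C_j(V)\otimes_{R_j}C_j(V)$. Let $\iota$ exchange the two factors, and put $\nu=1+\iota$. Then $\nu^2=0$, and $v\mapsto v\otimes v$ induces an isomorphism
\begin{equation}\label{tate}
C_j(V)\xrightarrow{\ \sim\ }\ker\nu/\im\nu .
\end{equation}
This is clear for finitely generated projective modules over the Boolean ring $R_j$, and every $R_j$-module is a filtered colimit of those. For $w\in\ker\nu$, we write $\overline w\in C_j(V)$ for its class. The map $w\mapsto\overline w$ commutes with local operators.

Steenrod's products $\smile_i$ \cite{St} are sums of pointwise products of pullbacks along face maps. So they are defined here, with values in $W$, and satisfy the usual coboundary formula. For a cocycle $x\in C_p(V)$, the cochains $y_i=x\smile_ix\in C_{2p-i}(W)$ satisfy
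\begin{equation}\label{steenrod}
\delta y_i=\nu y_{i-1},\qquad y_p=x\otimes x,\qquad y_i=0\ \text{ for }i<0\text{ or }i>p .
\end{equation}

\subsubsection{Transfer from $X$}\label{transfer}
Each leaf maps to $X$, uniquely up to $G$. A simplex $\sigma$ of a leaf is \emph{$r$-deep} if every cube is good in the convex hull of the $r$-neighbourhood of its image. That hull is finite and simply connected, so it lifts to the leaf. Hence the $r$-neighbourhood of $\sigma$ is a copy of the one in $X$. For fixed $r$, the simplices that are not $r$-deep have measure $O(1/N)$.

Let $A$ be a $G$-equivariant linear map between spaces of finite chains on $X$. By cocompactness it moves supports by a bounded distance. Copying it at all sufficiently deep simplices, and putting zero elsewhere, gives a local operator $A_N$. Any given finite list of identities between such maps, $\partial$ and $\delta$ holds for the copies, exactly, on the chains supported on sufficiently deep simplices. In particular, copying respects composition and transposition up to operators of rank $O(1/N)$.

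A matrix over $\F[G]$ is such a map, between direct sums of copies of the space of chains on one vertex orbit. Fix a nonprincipal ultrafilter on the integers $N$, and put
\[
\rho_G(A)=\#Y^{(0)}\cdot\lim_N\rho(A_N).
\]
The axioms of a rank function hold up to $O(1/N)$ before the limit. So $\rho_G$ is a rank function on $\F[G]$, and $\rho_G(A^*)=\rho_G(A)$. If $f_j$ is the number of $G$-orbits of $j$-simplices of $X$, the associated Betti numbers are
\begin{equation}\label{betti}
\beta_j(Y)=f_j-\rho_G(\partial_j)-\rho_G(\partial_{j+1})=\#Y^{(0)}\cdot\lim_Nb_j^N\ \geq0 .
\end{equation}

\subsection{The sign theorem}
We say that $Y$ is a \emph{Poincar\'e complex of dimension $n$ over $\F$} if it has a mod $2$ $n$-cycle $\zeta$ such that the cap product
\[
\phi=-\frown\zeta\colon C_c^{n-*}(X;\F)\longrightarrow C_*(X;\F)
\]
is a chain equivalence over $\F[G]$.

\begin{thm}\label{main}
Let $Y$ be a compact connected nonpositively curved cube complex that is a Poincar\'e complex of dimension $n$ over $\F$, and let $G=\pi_1Y$. Then, for the rank function $\rho_G$,
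\[
\beta_j(Y)=0\qquad\text{whenever }2j\neq n .
\]
Consequently, if $M$ is a closed aspherical manifold of dimension $2k$ whose fundamental group acts properly and cocompactly on a CAT(0) cube complex, then
\[
(-1)^k\chi(M)\geq0 .
\]
\end{thm}

\begin{proof}
We have $b_m^N=0$ for $m>\dim X$. By Lemma~\ref{upper} below and descending induction, $b_j^N=O(1/N)$ for all $j>n/2$. So $\beta_j(Y)=0$ for these $j$, by \eqref{betti}.

Betti numbers defined by a rank function depend only on the chain homotopy type of a bounded complex of finitely generated projectives. Indeed, equivalent complexes become isomorphic after adding contractible ones, whose Betti numbers vanish. Since $\rho_G$ is invariant under $*$, Poincar\'e duality gives $\beta_j(Y)=\beta_{n-j}(Y)$. This proves the first statement.

In the second statement, $G=\pi_1M$ is torsion-free, so it acts freely on the cube complex $X$. The quotient $Y$ is homotopy equivalent to $M$, and is therefore a Poincar\'e complex over $\F$, whether or not $M$ is orientable. The ranks cancel in the alternating sum of \eqref{betti}, so
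\[
(-1)^k\chi(M)=(-1)^k\sum_j(-1)^j\beta_j(Y)=\beta_k(Y)\geq0 .\qedhere
\]
\end{proof}

\begin{lem}\label{acyclic}
Let $V=\cU^r$ be the module of row vectors and $W=V\otimes_RV$. Let $w\in C_m(W)$ be a cycle, with $m>0$. For every $\varepsilon>0$ there is $e\in M_r(\cU)$ with $\rho(1-e)<\varepsilon$ such that $w\cdot(e\otimes e)$ is a boundary.
\end{lem}

\begin{proof}
Let $\mathcal P_j$ be the $\Lambda$-bimodule of Borel $\F$-valued functions on triples $(u,\sigma,v)$, where $u,v$ are vertices and $\sigma$ is a $j$-simplex of one leaf, that vanish on triples of large diameter. The base vertex map identifies $\mathcal P_j$ with $\Lambda\otimes_RR_j\otimes_R\Lambda$.

The boundary in the variable $\sigma$ makes $\mathcal P_*\to\Lambda$ a resolution. To see this, note that a reduced cycle supported in a ball of a leaf bounds in the convex hull of that ball. The size of the hull is bounded in terms of the radius, and the filling can be chosen in a Borel way.

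Since $R$ is regular, each $\mathcal P_j$ is flat as a right $\Lambda$-module, and $\mathcal P_*\otimes_\Lambda V$ is a flat resolution of $V$. Let $V^t$ be $V$ with the right action $v\cdot\lambda=\lambda^*v$. Then $V^t\otimes_\Lambda\mathcal P_*\otimes_\Lambda V=C_*(W)$, because a change of base vertex acts diagonally on the two factors. The involution of $\cU$ identifies $V^t$ with the module of column vectors. Hence
\[
H_m(C_*(W))=\Tor_m^\Lambda(V^t,V)=M_r\big(\Tor_m^\Lambda(\cU,\cU)\big),
\]
and $e\otimes e$ acts by $\theta\mapsto e^*\theta e$.

Let $\theta$ be the class of $w$. By Prop.~\ref{ring} there are $a,b\in M_r(\cU)$ with $a\theta b=0$ and $\rho(1-a),\rho(1-b)<\varepsilon/2$. By \eqref{kill}, choose $e$ with $e=a^*e=be$ and $\rho(1-e)<\varepsilon$. Then $e^*\theta e=e^*a\theta be=0$.
\end{proof}

\begin{lem}\label{upper}
Suppose that $Y$ is a Poincar\'e complex of dimension $n$ over $\F$. For $j>n/2$,
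\[
b_j^N\leq\sum_{m>j}b_m^N+O(1/N).
\]
\end{lem}

\begin{proof}
Choose equivariant maps $\psi$ and $h$ on $X$ with
\[
\delta\psi=\psi\partial,\qquad\phi\psi+1=\partial h+h\partial .
\]
We use the same letters for their copies on the leaves. Fix a depth, independent of $N$, large enough for the following. If $z$ is supported on simplices of this depth, then the two identities hold on $z$, and $\partial\phi=\phi\delta$ holds on all cochains supported on simplices having a face in the support of $\psi z$.

The cycles in $C_j(\cU)$ supported at this depth form a finitely generated submodule, of codimension $O(1/N)$ in the module of all cycles. Choose generators $z^1,\dots,z^r$ of it. Regard $z=(z^1,\dots,z^r)$ as a cycle in $C_j(V)$, where $V=\cU^r$. Its homology class is a map
\[
[z]\colon\cU^r\longrightarrow H_j(C_*(\cU))
\]
of right modules, and $\rho([z])\geq b_j^N-O(1/N)$. It suffices to prove that $\rho([z])\leq\sum_{m>j}b_m^N$.

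Put $p=n-j$. Then $x=\psi z$ is a $p$-cocycle, and $\phi x$ is homologous to $z$. If $p<0$, then $[z]=0$ and we are done. Otherwise put
\[
\eta_i=\phi(x\smile_ix)\in C_{2j-n+i}(W).
\]
By \eqref{steenrod},
\[
\partial\eta_i=\nu\eta_{i-1},\qquad\eta_i=0\ \text{ for }i>p,\qquad\nu\eta_p=0,\qquad\overline{\eta_p}=\phi x .
\]

To \emph{cut by} $e\in M_r(\cU)$ will mean to multiply all $V$-valued chains on the right by $e$, and all $W$-valued chains by $e\otimes e$. Cutting commutes with local operators, with $\nu$ and with \eqref{tate}. So it preserves all the relations above and below.

\smallskip\noindent
\emph{Step 1: going up.}
We construct $w_i\in C_{2j-n+i+1}(W)$, for $i\geq0$, such that
\begin{equation}\label{ladder}
\partial w_i=\eta_i+\nu w_{i-1},\qquad w_{-1}=0 .
\end{equation}
Suppose that \eqref{ladder} holds up to $i-1$. Then $\eta_i+\nu w_{i-1}$ is a cycle, since its boundary is $\nu\eta_{i-1}+\nu(\eta_{i-1}+\nu w_{i-2})=0$. Its degree $2j-n+i$ is positive. By Lemma~\ref{acyclic} it bounds after a cut by some $e$ with $\rho(1-e)$ as small as we wish, and this defines $w_i$.

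The chain groups vanish above $\dim X$. So only finitely many cuts are needed, and $w_i=0$ for large $i$. Given $\varepsilon>0$, we arrange that the numbers $\rho(1-e)$ in this step have sum less than $\varepsilon$.

\smallskip\noindent
\emph{Step 2: going down.}
Suppose that $i>p$ and $w_{i'}=0$ for all $i'>i$. Equation \eqref{ladder} for $i+1$ gives $\nu w_i=0$. Equation \eqref{ladder} for $i$ gives $\partial\overline{w_i}=0$. Thus $\overline{w_i}$ is a $V$-valued cycle of degree $m=2j-n+i+1>j$.

Its class is a map $\cU^r\to H_m(C_*(\cU))$, of rank at most $b_m^N$. By \eqref{kill} it vanishes after a cut by some $e$ with $\rho(1-e)\leq b_m^N$. Then $\overline{w_i}=\partial v$ for some $v$, and by \eqref{tate}
\[
w_i=\partial(v\otimes v)+\nu w'
\]
for some $w'$. Replace $w_i$ by $0$, and $w_{i-1}$ by $w_{i-1}+\partial w'$. Since $\partial w_i=\nu\partial w'$, all the equations \eqref{ladder} still hold.

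Repeating this, we reach $w_i=0$ for all $i>p$, with at most one cut for each degree $m>j$.

\smallskip\noindent
\emph{Step 3: conclusion.}
Now $\nu w_p=0$, and \eqref{ladder} for $i=p$ gives $\partial\overline{w_p}=\overline{\eta_p}$. Let $a$ be the product of all the matrices by which we have cut. In terms of the original cocycle $x$, we have shown that $(\phi x)a$ is a boundary. So $[z]a=0$, and
\[
\rho([z])=\rho\big([z](1-a)\big)\leq\rho(1-a)\leq\varepsilon+\sum_{m>j}b_m^N .
\]
As $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\section{Examples}\label{examples}

\subsection{The torus}
Let $X$ be the square tiling of the plane and $G=\mathbb Z^2$. A square is deleted when its two walls have the same colour, which has probability $1/N$. Counting cubes per vertex gives
\[
b_0^N-b_1^N+b_2^N=1-2+\Big(1-\frac1N\Big)=-\frac1N .
\]
So the lamination does not have the Euler characteristic of $Y$. It is recovered only in the limit.

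\subsection{The reflection trick}\label{reflection}
Let $K$ be a compact aspherical PL manifold with boundary, and let $L$ be a flag PL triangulation of $\partial K$, with $m$ vertices. Put $H=\pi_1K$. Let $\widetilde L$ be the preimage of $L$ in the universal cover of $K$, and let $\mathsf W$ be the right-angled Coxeter group with nerve $\widetilde L$.

Davis's reflection trick \cite[Ch.~11]{Da} assembles $2^m$ copies of $K$ into a closed aspherical manifold $M$. Its fundamental group has finite index in $\mathsf W\rtimes H$ and contains $H$.

\begin{prop}\label{trick}
If $H$ is cubulated, then so is $\pi_1M$.
\end{prop}

\begin{proof}
Let $H$ act properly and cocompactly on a CAT(0) cube complex $X$. Choose, $H$-equivariantly, a finite convex subcomplex $X_v\subset X$ for each vertex $v$ of $\widetilde L$. Take these so large that $X_v\cap X_w\neq\varnothing$ whenever $v$ and $w$ are adjacent. For a simplex $\sigma$ of $\widetilde L$, put $X_\sigma=\bigcap_{v\in\sigma}X_v$, and put $X_\varnothing=X$. By the Helly property each $X_\sigma$ is nonempty.

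Let $D$ be the Davis complex of $\mathsf W$, whose cubes are the cosets $w\mathsf W_\sigma$. Define
\[
Z=\bigcup_{w,\sigma}(w\mathsf W_\sigma)\times X_\sigma\ \subset\ D\times X .
\]
The group $\mathsf W\rtimes H$ acts on $Z$ with finitely many vertex orbits, freely on the vertices. The complex $Z$ is locally finite, since each vertex of $X$ lies in finitely many $X_v$. So the action is proper and cocompact.

A simplex in the link of $(w,u)$ consists of a simplex $\sigma$ of $\widetilde L$ and a cube at $u$ contained in $X_v$ for all $v\in\sigma$. Since $\widetilde L$ and the links of $X$ are flag, and the $X_v$ are convex, this link is flag. The projection $Z\to D$ has contractible fibres $X_\sigma$ over the open cubes, so $Z$ is contractible. Hence $Z$ is CAT(0).
\end{proof}

For instance, let $H$ be a simple group of Burger and Mozes \cite{BM}. Let $K$ be a regular neighbourhood of its square complex in $\mathbb R^n$, with $n\geq5$. Then $\pi_1M$ is cubulated and contains an infinite simple group. It is not residually finite, so it does not virtually embed in a right-angled Artin group. The complex $Z$ is not a manifold in general. Th.~\ref{main} applies to $M$ nevertheless.

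\subsection{A Charney--Davis inequality for boundaries}
In \ref{reflection}, let $K$ have dimension $2k$ and cubulated fundamental group. The open cell of $\partial K$ dual to a simplex $\sigma\in L$ has dimension $2k-\#\sigma$, and in $M$ it is shared by $2^{\#\sigma}$ copies of $K$. Since $\chi(\partial K)=0$, Th.~\ref{main} and Prop.~\ref{trick} give
\[
(-1)^k\Big(\chi(K)+\sum_{\varnothing\neq\sigma\in L}\big(-\tfrac12\big)^{\#\sigma}\Big)=(-1)^k\,2^{-m}\chi(M)\geq0 .
\]
When $K$ is a ball, this is the Charney--Davis inequality for PL spheres, proved in \cite{Ch}.

\section*{Concluding remarks}
\begin{itemize}
\item Singer's conjecture for cubulated groups would follow from Th.~\ref{main} if the von Neumann rank of every matrix over $\mathbb Z[G]$ were at least the $\rho_G$-rank of its reduction mod $2$. We have not proved this.
\item The construction of $\cU$ works over any field. Characteristic two is needed for the squaring argument, and for odd primes the mod $p$ analogue of Singer's conjecture is false \cite{AOS}.
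\item Cocompactness is what makes the deleted cubes have small total measure. We do not know whether a proper action on a CAT(0) cube complex is enough for \eqref{hopf}.
\end{itemize}

\end{document}
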